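\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{say}[thm]{}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\f}{{\mathbb F}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\tors}{\operatorname{tors}}

\begin{document}

\title{Sasakian--Einstein structures on simply connected 5-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Dividing a compact quasi--regular Sasakian 5--manifold $L$ by its Reeb flow exhibits it as a Seifert circle bundle over a projective orbifold surface $(S,\Delta)$. Here $\Delta=\sum(1-\frac1{m_i})D_i$ and all local groups are cyclic. Positivity of the structure means that
$$
H:=-(K_S+\Delta)
$$
is ample, and then we call $(S,\Delta)$ a {\it cyclic log Del Pezzo surface}. As in \cite{ko09}, the bundle is {\it pre-SE} if, in addition, its Chern class is a rational multiple of $H$. Such a bundle is Sasakian--Einstein exactly when its base has an orbifold K\"ahler--Einstein metric \cite{bg}.

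A simply connected Sasakian--Einstein 5--manifold is spin, so by \cite{smale} it is determined by $H_2(L,\z)$. Set $M_\infty=S^2\times S^3$ and let $M_m$ be the simply connected spin 5--manifold with $H_2=(\z/m)^2$. Multiples denote connected sums, the empty sum being $S^5$.

\begin{say}[Earlier results]\label{earlier}
The starting point is the following result of Koll\'ar.

\begin{thm}\label{kollar} \cite[1.4]{ko05}, \cite[Thm.~7]{ko09}
Let $L$ be a compact 5--manifold with a positive Sasakian structure.
\begin{enumerate}
\item If $H_1(L,\z)=0$ then $\tors H_2(L,\z)$ is one of $(\z/m)^2$, $(\z/2)^{2n}$, $(\z/3)^4$, $(\z/3)^6$, $(\z/3)^8$, $(\z/4)^4$, $(\z/5)^4$.
\item If $H_2(L,\z)$ contains $(\z/5)^4$ or $(\z/3)^8$ then $b_2(L)=0$. If it contains $(\z/4)^4$ then $b_2(L)\le 1$.
\end{enumerate}
\end{thm}

For the other torsion groups one would also like to know the possible values of $b_2$, both for positive and for Einstein structures. These are Problems (1) and (3) of \cite{bn}. The following cases are known.

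A simply connected rational homology sphere has a positive Sasakian structure iff $H_2$ is listed in (\ref{kollar}.1) and is not $(\z/m)^2$ with $30\mid m$ \cite{ko05}. All of these are Sasakian--Einstein, the last cases being due to Park and Won \cite{pw}. So are all the $kM_\infty$ \cite{ko07}, as well as $M_\infty\#2M_4$ \cite{ko09} and $M_\infty\#2M_3$, $M_\infty\#3M_3$ \cite{bn}. For $kM_\infty\#M_m$, the bound $k\le 8$ is proved in \cite{ko05} when $m\ge12$, and examples with $k\le 8$ are in \cite{ko09,bg,bn}. A conjecture recorded in \cite{jkpw} predicts that $kM_\infty\#nM_2$ is Sasakian--Einstein for $k\le 8$. With $n$ arbitrary this is known for $k\le2$, see \cite{jkpw}. Finally, Jeong, Park and Won \cite{jpw} propose a conjectural list for the positive case.
\end{say}

This note solves both problems.

\begin{thm}\label{se.thm}
A simply connected compact 5--manifold has a Sasakian--Einstein structure iff it is one of the following.
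\begin{enumerate}
\item $kM_\infty\#nM_2$ for any $k,n\ge0$.
\item $kM_\infty\#M_m$ for $m\ge3$ and $0\le k\le 8$, where $k\neq 0$ if $30\mid m$.
\item $kM_\infty\#2M_3$ for $0\le k\le 2$.
\item $kM_\infty\#3M_3$ or $kM_\infty\#2M_4$ for $0\le k\le 1$.
\item $4M_3$ or $2M_5$.
\end{enumerate}
\end{thm}

\begin{thm}\label{pos.thm}
A simply connected compact spin 5--manifold has a positive Sasakian structure iff it is listed in (\ref{se.thm}) or it is
\begin{enumerate}
\item $kM_\infty\#M_m$ for $m\in\{3,4,5\}$ and $k\ge 9$, or
\item $kM_\infty\#2M_3$ for $k\ge3$.
\end{enumerate}
All of these have a pre-SE structure.
\end{thm}

It is remarked in \cite{ko09} that every topological obstruction known at the time followed from the pre-SE condition. By the two theorems, infinitely many pre-SE 5--manifolds carry no Sasakian--Einstein structure at all.

The statement (\ref{kollar}.2) also extends without any assumption on $\pi_1$ or $w_2$.

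\begin{thm}\label{pi1.thm}
Let $L$ be a compact 5--manifold with a positive Sasakian structure.
\begin{enumerate}
\item If $H_2(L,\z)\supset(\z/3)^6$ then $b_2(L)\le1$.
\item If $H_2(L,\z)\supset(\z/q)^2$ for a prime $q\ge7$ then $b_2(L)\le 8$. If the structure is Einstein, this also holds for $q=5$.
\end{enumerate}
\end{thm}

All the new upper bounds come from a result on Picard numbers.

\begin{thm}\label{surf.thm}
Let $(S,\Delta)$ be a cyclic log Del Pezzo surface and $D$ a component of $\Delta$ with genus $g\ge1$ and coefficient $1-\frac1m$, where $m\ge3$.
\begin{enumerate}
\item If $m=3$ and $g\ge3$ then $\rho(S)\le2$.
\item If $m=3$, $g=2$ and $(S,\Delta)$ is K\"ahler--Einstein then $\rho(S)\le3$.
\item If $g=1$, and either $m\ge6$ or $(S,\Delta)$ is K\"ahler--Einstein, then $\rho(S)\le9$.
\end{enumerate}
\end{thm}

This is proved in Sections 2 and 3. Section 4 contains the constructions. The new Einstein examples are $kM_\infty\#nM_2$ for arbitrary $k$ and $n$, and $2M_\infty\#2M_3$. I have not been able to compare (\ref{pos.thm}) with the list in \cite{jpw}, and I claim no priority for the existence of positive structures on the manifolds (\ref{pos.thm}.1--2).

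\section{Reduction to lattice polygons}

\begin{say}[Quoted results]\label{facts}
We use inversion of adjunction and the classification of log canonical (lc) surface pairs \cite{km}, and the following facts.
\begin{enumerate}
\item A positive Sasakian structure can be perturbed to a quasi--regular one \cite{bg}. For the latter, $S$ is rational, the $D_i$ are smooth, at most one of them is irrational, and $b_2(L)=\rho(S)-1$. If $H_1(L,\z)=0$ then $\tors H_2(L,\z)=\sum(\z/m_i)^{2g(D_i)}$ \cite[5.7, 6.3]{ko05}.
\item If $(S,\Delta)$ is K\"ahler--Einstein then it is K-semistable \cite{berman}. Hence $(S,\Delta+\frac13M)$ is lc for every effective $\mathbb Q$-divisor $M\equiv H$ \cite{fo,bj}.
\item If $(S,\Delta+M)$ is lc for every such $M$ then $(S,\Delta)$ is K\"ahler--Einstein \cite{dk}.
\end{enumerate}
Irregular structures play no role once there is an irrational $D_i$. Indeed, perturbing an irregular structure inside the closure of its Reeb flow gives a pair $(S,\Delta)$ with a nontrivial $\cc^*$-action. An irrational $D_i$ would be fixed pointwise. Then $S$ would be birationally ruled over $D_i$, but $S$ is rational.
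\end{say}

\begin{say}[Set--up]\label{setup}
Let $(S,\Delta)$ be as in (\ref{surf.thm}). As in \cite[15, 17]{ko09}, we push the boundary down to a simple model and ask what can be blown up there.

On the minimal resolution, $K_S+\Delta$ pulls back to $K+(1-\frac1m)D+\Gamma$, where $\Gamma\ge0$ and $D+\Gamma$ has normal crossings. If a component of $\Gamma$ with coefficient $c\ge\frac1m$ meets $D$, blow up the intersection point. The new curve has coefficient $c-\frac1m\geq 0$. After finitely many steps we get a surface $\hat S$ on which
$$
\mbox{every component of $\Gamma$ that meets $D$ has coefficient $<\tfrac1m$.}
\eqno{(\ref{setup}.1)}
$$
Represent $H$ by $\frac1\nu$ times a general member of $|\nu H|$, with $\nu$ large and divisible, and put $B:=\Gamma+H$. Then $K_{\hat S}+(1-\frac1m)D+B\equiv0$. Transforms on other models are denoted by the same letters.

A {\it valuation} means a positive integer multiple of some $\ord_C$. Let $A(w)$ be its log discrepancy with respect to $(1-\frac1m)D+B$. Every curve on $\hat S$ has $0<A\le1$. If $G\ne D,H$ is a curve on $S$ then $A(G)=1/n$ for an integer $n$, and we call $w=n\cdot\ord_G$ the {\it vertex} of $G$. Thus $A(w)=1$. Since $H$ is ample on $S$, it meets $G$, and it does so in general points.
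\end{say}

\begin{say}[Stars]\label{star}
A {\it star} is a normal projective surface $W$ birational to $S$, together with a smooth rational curve $\ell\subset W$ with three marked points. A marked point is one of the following:
\begin{enumerate}
\item a cyclic quotient point of order $p$, not on $D$, where $(W,\ell)$ is plt, or
\item a smooth point where $D$ crosses $\ell$ transversally. Here we set $p:=m$.
\end{enumerate}
All other points of $\ell$ are smooth points of $W$ not on $D$, and there we set $p:=1$. Put $N:=1/A(\ell)$. We require that the crepant transform of the boundary be
$$
(1-\tfrac1m)D+(1-\tfrac1N)\ell+R\quad\mbox{with } R\ge0.
$$
Set $\kappa:=N(R\cdot\ell)$ and $\kappa_x:=N(R\cdot\ell)_x$, so that $\kappa=\sum_x\kappa_x$. The {\it vertices of the star} are the vertices whose center is $\ell$ or a point of $\ell$. If there is a vertex over $x$ then $\kappa_x>0$. If $\ell$ itself gives a vertex, then $N$ is an integer and the $\kappa_x$ of the points carrying vertices add up to less than $\kappa$.

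For $w$ centered at $x\in\ell$, let $a=a(w)$ be $p$ times its log discrepancy with respect to $(1-\frac1m)D+\ell$. This is a positive integer. Inversion of adjunction gives $w(R)\le a\cdot(R\cdot\ell)_x$, that is,
$$
N A(w)\ge w(\ell)+a\bigl(\tfrac Np-\kappa_x\bigr).
\eqno{(\ref{star}.3)}
$$
In particular, if $A(w)\le1$ then
$$
\kappa_x\ge c(w):=\tfrac{w(\ell)}a+N\bigl(\tfrac1p-\tfrac1a\bigr).
\eqno{(\ref{star}.4)}
$$

Near a marked point $W$ is toric. The toric boundary consists of $\ell$ and either $D$ or a general curve germ through the far end of the exceptional chain. We call the cone of toric valuations an {\it arm}. Choose lattice coordinates $(a,b)$, with $a$ as above, such that the arm is spanned by $\ord_\ell=(0,1)$ and its {\it end} $(p,\beta)$. The end has $A=1$. On a {\it $D$-arm} the end is $m\cdot\ord_D$ and we take $\beta=0$. Then
$$
w(\ell)=b-\tfrac{a\beta}p\quad\mbox{and}\quad c(a,b)=\tfrac{b-N}a+\tfrac{N-\beta}p .
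$$
The function $A$ is convex on the arm. It has a break along each toric vertex, because $H$ meets that curve in general points. So the toric vertices are extreme points of the convex set $\{A\le1\}$, and we order them from $(0,N)$ to the end. On them $c$ is positive and strictly decreasing. For each $b\le N$, the arm has at most one vertex $(a,b)$ with $a>0$.

In all our applications there is a smooth surface that is dominated both by $\hat S$ and by a resolution of $W$ which is toric over $\ell$. We make this part of the definition.
\end{say}

\begin{lem}\label{count}
Let $u=(p',\beta')$ be the end of an arm or one of its toric vertices. Let $u_1,\dots,u_s$ be toric vertices that precede $u$ and have $a\le p'$. Then $a_1<\dots<a_s$ and, if $s\ge2$,
$$
p'\bigl(\kappa_x-c(u)\bigr)>\sum_{i=2}^s\frac1{a_i-a_{i-1}}\ge\frac{(s-1)^2}{p'-1}.
$$
\end{lem}

Proof. The $u_i$ lie on the upper boundary of $\{A\le1\}$, so the $a_i$ increase. Put $u_0=(0,N)$ and let $y_i$ be the height at $a=p'$ of the line through $u_{i-1}$ and $u_i$. Put $y_{s+1}=\beta'$. By (\ref{star}.4) the left hand side is at least $y_1-\beta'$, and by convexity $y_1>\dots>y_{s+1}$.

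For $2\le i<s$ the slope drops at $u_i$ by at least $1/\bigl((a_i-a_{i-1})(a_{i+1}-a_i)\bigr)$. Hence $y_i-y_{i+1}\ge1/(a_i-a_{i-1})$. This also holds for $i=s$, since $(a_s-a_{s-1})y_s\in\z$. The last inequality is Cauchy--Schwarz.\qed
\medskip

Unless stated otherwise, we use this with $u$ the end, where $c(u)=0$.

A vertex that is not toric lies over a point $y$ of a toric prime divisor $C$ (possibly $\ell$), where $y$ is on no other toric divisor. We say that it {\it branches off} $C$. Let $C^+$ be the exceptional curve of the blow up of $y$.

\begin{lem}\label{branch}
If a vertex branches off $C$ then $A(C^+)\le1$ and $\kappa_x\ge \ord_C(\ell)\cdot NA(C)$. If the right hand side is at least $\kappa$, then the star has only one vertex.
\end{lem}

Proof. Start from the smooth surface at the end of (\ref{star}) and blow up the successive centers of the vertex. Both $C$ and $C^+$ appear, so they are curves on $\hat S$. Thus $A(C)\le 1$ and $A(C)+1-\mult_yR=A(C^+)\le1$. The projection formula gives $(R\cdot\ell)_x\ge\ord_C(\ell)\mult_yR$, which proves the first claim.

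In the second case all these estimates for $R$ are equalities. So $R$ meets the total transform of $\ell$ only in $C^+\setminus C$, with $R\cdot C^+\le1=A(C^+)$. A further blow up is possible only at a point through which all of $R$ passes transversally, and then the same situation recurs. Hence $H$ meets only one curve over $\ell$.\qed

\begin{lem}\label{stab}
Assume that $-K_W\equiv(1-\frac1m)D+\theta\ell$. Then $\kappa=\bigl(1+N(\theta-1)\bigr)\ell^2$.

Assume also that $(S,\Delta)$ is K\"ahler--Einstein and $\theta>1$. Suppose that all curves of $S$ contracted in $W$, and all components of $\Delta$ other than $D$, give vertices of the star. If
$$
A_\theta(w):=\tfrac ap-(\theta-1)w(\ell)\le1
$$
for every vertex over a point of $\ell$, then $N(\theta-1)\le2$.
\end{lem}

Proof. The first claim holds since $R\equiv(\theta-1+\frac1N)\ell$. Next, $A_\theta$ is the log discrepancy of $(W,(1-\frac1m)D+\theta\ell)$. Write the crepant transform of this pair on $S$ as $(S,\Delta+M)$. Then $M\equiv H$, and our assumptions say that $M\ge0$. Since $\ord_\ell M=\frac1N+\theta-1$, the claim follows from (\ref{facts}.2).\qed

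\section{The higher genus cases}

In this section $m=3$ and $g\ge2$. We may assume that $\hat S\ne\p^2$.

\begin{say}[The ruled model]\label{ruled}
Choose a birational morphism $\hat S\to\f_e$. Let $E$ be the minimal section and $F$ a fiber. From $\frac23(D\cdot F)<2$ we get $D\cdot F=2$. After elementary transformations at the singular points of $D$, we may assume that $D$ is smooth on $\f_e$. Then
$$
D\equiv2E+(g+1+e)F\quad\mbox{and}\quad B\equiv\tfrac23E+\tfrac{e+4-2g}3F.
$$
Since $B$ is big, $e>0$. Since $B\cdot E\le-e/3$, the coefficient of $E$ in $B$ is at least $\frac13$. By (\ref{setup}.1), every point of $D\cap E$ is blown up in $\hat S$. Elementary transformations at these points keep $D$ smooth and lead to $e=g+1$ and $D\cap E=\emptyset$.

Write $B=(\frac23-r)E+\sum(1-\alpha_i)F_i+R_0$, where $R_0$ contains neither $E$ nor a fiber. Then $r=R_0\cdot F\in(0,\frac13]$, $A(E)=\frac13+r$ and $A(F_i)=\alpha_i$. The inequality $R_0\cdot E\ge0$ reads
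$$
\textstyle\sum(1-\alpha_i)+(g+1)r\le\frac{5-g}3.
\eqno{(\ref{ruled}.1)}
$$
In particular $g\le4$. Call a fiber {\it special} if one of its points is blown up in $\hat S$. The boundary has multiplicity at least 1 at such a point, so
$$
1-\alpha_i+r\ge\tfrac13\quad\mbox{if $F_i$ is special.}
\eqno{(\ref{ruled}.2)}
$$
Let $n(F)$ be the number of curves of $S$ lying over $F$. Put $\epsilon=1$ if $E$ is a curve on $S$, and $\epsilon=0$ otherwise. Summing over the special fibers,
$$
\rho(S)\le 1+\epsilon+\textstyle\sum\bigl(n(F_i)-1\bigr).
\eqno{(\ref{ruled}.3)}
$$
If $\epsilon=1$ then $r=\frac16$, and (\ref{ruled}.1) is strict because $H$ meets $E$.
\end{say}

\begin{lem}\label{fiber}
Let $F$ be a special fiber with $\alpha:=A(F)\ge\frac13+2r$. Then $n(F)\le2$. If $r=\frac16$ and $\alpha>\frac34$ then $n(F)\le1$.
\end{lem}

Proof. Blowing up a crossing of two curves $C,C'$ gives a curve with $A=A(C)+A(C')-\mu$, where $\mu\le r$ is the multiplicity of $R_0$. For a point on $C$ alone, take $A(C')=1$. Only blow ups with $A\le1$ occur in $\hat S$. If the new curve lies on $S$ then $1/A\in\z$ and $\mu>0$.

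Since $\alpha>r$, only the points of $F$ on $E$ or on $D$ can be blown up. The point $E\cap F$ gives a curve $G_E$ with $A=\alpha+\frac13+r-\mu\ge\frac23+2r$, so no point of $G_E$ is blown up. If $G_E$ lies on $S$ then $\frac23-r<\alpha\le\frac23$, hence $\frac59<\alpha\le\frac23$. If $F$ lies on $S$ then $\alpha\in\{\frac12,1\}$. Note also that $r=\frac16$ implies $\alpha\le\frac56$ by (\ref{ruled}.2).
\medskip

{\it Case 1.} $F$ is transversal to $D$. The two points of $F\cap D$ give curves $G,G'$ with $A=\alpha+\frac13-\mu\ge\frac23+r$. On $G$ only the point $G\cap D$ can be blown up. If this happens then $R_0$ has multiplicity $r$ at both centers and at all later ones. So $R_0$ meets only the last curve and $n(F)\le1$. The same goes for $G'$.

Otherwise the candidates are $F,G_E,G,G'$. If $G$ lies on $S$ then $\mu=\alpha-\frac23>0$. So for $\alpha\le\frac23$ only $F$ and $G_E$ remain. For $\alpha>\frac23$ the curve $G_E$ is excluded, $F$ needs $\alpha=1$, and $G,G'$ together need $\alpha\le\frac23+\frac r2$. Both claims follow.
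\medskip

{\it Case 2.} $F$ is tangent to $D$. Two blow ups, with exceptional curves $G_1,G_2$, give normal crossings. The multiplicities of $R_0$ satisfy $\mu_2\le\mu_1$ and $\mu_1+\mu_2\le r$. We have
$$
A(G_1)=\alpha+\tfrac13-\mu_1\ge\tfrac23+r,\qquad
\delta:=A(G_2)=2\alpha-\tfrac13-\mu_1-\mu_2\ge\tfrac13+3r.
$$
The only further points on $G_1\cup G_2$ that can be blown up are $G_2\cap D$ and $G_2\cap F$. They give curves $G_3,G_4$ with $A>\frac23+r$, on which nothing is blown up. The following conditions are necessary for lying on $S$:
$$
\begin{array}{lll}
G_1:\ \delta=1+\mu_1-\mu_2>1,\quad& G_2:\ \delta\in\{\frac12,1\},\quad& G_3:\ \frac23<\delta\le\frac56,\\[1ex]
G_E:\ \frac59<\alpha\le\frac23,& F:\ \alpha\in\{\frac12,1\},& G_4:\ \alpha\le\frac7{15}.
\end{array}
$$
For the last entry, $A(G_4)=1$ gives $3\alpha\le\frac43+r$, and $r\le\frac12(\alpha-\frac13)$. The conditions in each row exclude each other, and the whole second row fails for $\frac34<\alpha\le\frac56$.\qed

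\begin{say}[Proof of (\ref{surf.thm}.1)]
Let $g\ge3$. By (\ref{ruled}.1--2), $\epsilon=0$ and there is at most one special fiber. It has $\alpha\ge\frac13+4r$. Thus $\rho(S)\le2$ by (\ref{fiber}) and (\ref{ruled}.3).\qed
\end{say}

\begin{say}[Proof of (\ref{surf.thm}.2)]
Let $g=2$. Three special fibers would force equality in (\ref{ruled}.1--2). Then $H\equiv h(E+3F)$ on $\f_3$ for some $h$, and $H$ has multiplicity $h$ at three blown up points. This gives $H^2\le0$ on $\hat S$, which is impossible.

If there are two special fibers then both satisfy $\alpha_i\ge\frac13+2r$. If moreover $\epsilon=1$, then one of them has $\alpha_i>\frac34$. So $\rho(S)\le3$ by (\ref{fiber}). If there is no special fiber then $\rho(S)\le2$.

We are left with exactly one special fiber $F$. In both cases below we get a star with $\rho(W)=1$, so $\rho(S)$ is at most its number of vertices. Since there is no other special fiber, no vertex branches off $E$. By (\ref{setup}.1) and $r\le\frac13$, every component of $\Delta$ other than $D$ gives a vertex of the star.
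\medskip

{\it Case 1.} $F$ is transversal to $D$. Take $W=\p(1,1,3)$ and $\ell=F$. All arms have $p=3$, and $\theta=1$, $\kappa=\frac13$, $N\ge1$. Every valuation over $F$ has $w(\ell)\ge1$, hence $NA(w)\ge1$ by (\ref{star}.3). So all vertices are toric by (\ref{branch}).

A vertex with $a\ge3$ has $c\ge\frac13$, so it is the first one on its arm. Later vertices would also have $a\ge3$, so there are none. Two vertices with $a\le2$ on one arm are excluded by (\ref{count}). Thus each arm has at most one vertex. If $\ell$ gives a vertex then $N\in\z$. Every other vertex then has $c\ge\frac16$, so there is at most one of them. Hence $\rho(S)\le3$.
\medskip

{\it Case 2.} $F$ is tangent to $D$. Blow up twice as in (\ref{fiber}) and contract $E,F,G_1$. We get $W=\p(1,2,5)$ and $\ell=G_2$, with
$$
\theta=\tfrac43,\qquad\kappa=\tfrac{N+3}{30},\qquad N\ge\tfrac35 .
$$
The ends are $(2,-1)$, $(3,0)$ and $(5,2)$. On the last arm $F=(1,1)$ and $E=(2,1)$.
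\medskip

{\it Claim.} Every vertex has $a\le p$.
\medskip

Let $A(w)\le1$ and $a>p$. If $p\le3$ then $w(\ell)\ge\frac{p+1}6$, so $c(w)\ge\min\{\frac N3,\frac16+\frac N{12}\}>\kappa$. If $p=5$ then $c(w)\le\kappa$ gives $10w(\ell)\le a$, with strict inequality if $a>6$. A toric valuation has $10w(\ell)-a=5(2b-a)$. So a toric vertex with $a>5$ would be $n\cdot\ord_E$ with $n\ge3$, but $A(E)>\frac13$. If a vertex branches off $C\ne E$, take $w=\ord_{C^+}$, which has $a=a(C)+5$. This forces $C=F$. But $A(F^+)\ge A(F)+1-r>1$, since $A(F)\ge3r$ by (\ref{ruled}.1). The Claim is proved.

Now (\ref{stab}) gives $N\le6$ and $\kappa\le\frac3{10}$. A non--toric vertex either has $a>p$, or lies over an unmarked point and has $c\ge1$. So all vertices are toric.

On the arms with $p=2,3$, a vertex with $a=p$ would have $c\ge\frac1p>\kappa$. By (\ref{count}), these arms have at most one vertex each. The possible values of $c$ are
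$$
\tfrac{2b+1-N}2\quad(p=2),\qquad b-\tfrac{2N}3\ \mbox{ or }\ \tfrac b2-\tfrac N6\quad(p=3).
$$

Suppose that the arm with $p=5$ has three vertices $u_1,u_2,u_3$. If $a_3\le4$ then $5\kappa>\frac32$ by (\ref{count}), which is false. So $u_3=(5,3)$, $c(u_3)=\frac15$ and $N>3$. Using (\ref{count}) with $u=u_3$ we get $a_2=4$. Then $\kappa>c(u_2)\ge c(4,4)=\frac35-\frac N{20}\ge\frac3{10}$, again a contradiction.

Assume that there are at least four vertices in all. One possibility is that all three arms are occupied. Then $0<c\le\kappa$ on the arm with $p=2$ gives $N\in[\frac34,1)\cup[\frac{21}8,3)\cup[\frac92,5)$. Otherwise $\ell$ gives a vertex, and the arm with $p=5$ and one more arm are occupied. Then $N\in\z$, that arm has $p=3$, and $N=5$. In both situations the arms with $p=3$ and $p=5$ are occupied.

If $N<1$, the vertex with $p=3$ has $c>\frac13$. If $\frac{21}8\le N<3$, a vertex with $p=5$ has $b\ge3$, so $c\ge\frac15>\kappa$. If $\frac92\le N\le5$, the smallest positive values of $c$ on these two arms are $c(2,2)=1-\frac N6$ and $c(4,3)=\frac{7-N}{20}$. Their sum is at least $\kappa$, with equality only for $N=5$. In that case $\ell$ gives a vertex, so the sum must be less than $\kappa$. All cases are impossible, and $\rho(S)\le3$.\qed
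\end{say}

\section{The elliptic series}

Here we prove (\ref{surf.thm}.3). Thus $g=1$ and $m\ge3$. The K\"ahler--Einstein condition is used only in (\ref{large.t}).

\begin{say}[The anticanonical model]\label{antican}
On $\hat S$, adjunction gives $D^2=m(B\cdot D)>0$. Since $\hat S$ is rational, $K+D$ is effective, and a curve on which it is negative is a $(-1)$-curve disjoint from $D$. Contract such curves until $K+D$ is nef. Then $K+D\equiv0$ by the Hodge index theorem. Contracting the $(-2)$-curves, we get a Del Pezzo surface $X$ with Du Val singularities. The morphism $\hat S\to X$ contracts exactly the curves disjoint from $D$.

Let $r$ be the total rank of the singularities of $X$, and $n$ the number of curves of $S$ contracted in $X$. Then
$$
\rho(S)\le\rho(X)+n\le9-r+n.
\eqno{(\ref{antican}.1)}
$$
We may assume that $n>0$. The {\it level} $b(w)$ of a valuation is its log discrepancy with respect to $(X,D)$. A vertex centered at a point of $X$ has level at least 2, since $H$ passes through that point. A valuation of level 2 over a singular point is either twice a $(-2)$-curve of the minimal resolution or the blow up of a point on such a curve.
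\end{say}

The next step is the usual vanishing argument of Nadel and Shokurov. It applies because of (\ref{setup}.1).

\begin{lem}\label{nadel}
There is a point $o\in X$ with the following property. If $w$ is centered at a point of $X\setminus D$, $A(w)\le1$ and $b(w)\ge2$, then the center is $o$ and $w(\mathfrak m_o)\ge2b(w)-2$.
\end{lem}

Proof. Let $\mathcal J$ be the multiplier ideal of $(X,mB)$. By (\ref{setup}.1) it has finite colength. Take a log resolution $\pi:Y\to X$ through $\hat S$ and write $\pi^*B=Z+H$. Then $\mathcal J=\pi_*\mathcal O_Y(K_{Y/X}-\lfloor mZ\rfloor)$. Since $mB\equiv-K_X$,
$$
K_{Y/X}-\lfloor mZ\rfloor\equiv K_Y+\{mZ\}+mH .
$$
Kawamata--Viehweg vanishing gives $H^1(X,\mathcal J)=0$, so the colength is at most 1.

Every $f\in\mathcal J$ satisfies $w(f)+b(w)>m\,w(B)\ge3(b(w)-1)$. So $\mathcal J$ is the maximal ideal of the center of $w$, and the inequality follows.\qed

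\begin{say}[The type of the point $o$]\label{type}
At a smooth point $w(\mathfrak m_o)\le b/2$, so $o$ is singular. At a point of type $A$ we have $w(\mathfrak m_o)\le b$, so every vertex has $b=w(\mathfrak m_o)=2$. Hence it is twice a $(-2)$-curve or the blow up of a node of the chain. These valuations are collinear in the toric cone of $o$, so at most two of them are extreme points of $\{A\le1\}$. For $A_1$ there is only one candidate. Thus $n\le r$ and we are done.

From now on $o$ has type $D$ or $E$. Let $\ell$ be the branch curve of its Dynkin diagram and let $W_0\to X$ extract $\ell$ only. This is a star with $N>1$. Its three arms, called {\it Du Val arms}, have ends $(p_i,1)$, and the coordinate $b$ is the level. Put $\eta:=-\ell^2=\sum\frac1{p_i}-1$. Then $\eta\le\frac1{p_i}$ for each $i$, and $\kappa=(N-1)\eta$. Since $b=\frac ap+w(\ell)$, (\ref{star}.3) becomes
$$
NA(w)\ge b+a\bigl(\tfrac{N-1}p-\kappa_x\bigr)\ge b
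\eqno{(\ref{type}.1)}
$$
for all $w$ over $o$. In particular, these vertices have level at most $N$.
\medskip

{\it Claim \ref{type}.2.} No vertex branches off an end curve $C=(p-1,1)$ of the diagram.
\medskip

Otherwise $C^+$ has level 2 and $a=2p-1$. By (\ref{nadel}), $C$ has coefficient at least 2 in the fundamental cycle. This leaves $E_6$ with $p=2$, $E_7$ with $p=2,3$, and $E_8$, where $\eta=\frac16,\frac1{12},\frac1{30}$ respectively. In each case
$$
c(C^+)=\tfrac{N-1}p-\tfrac{N-2}{2p-1}>(N-1)\tfrac{p-1}{p(2p-1)}\ge\kappa,
$$
contradicting (\ref{star}.4).
\medskip

All other toric curves of $\hat S$ on the arm have $\ord_C(\ell)\ge\frac2p$. So the lower bound in (\ref{branch}) is at least $\frac2p$ on a Du Val arm, and it is 1 for $C=\ell$. Also, every vertex of level 2 over a Du Val arm has $w(\ell)\ge\frac2p$.

Suppose that $N\le3$. Then $\kappa\le\frac2{p_i}$ for each $i$, so either $n=1$ or all vertices are toric. If a vertex with $a>0$ has level $N$, then $c\ge\kappa$. All vertices then lie on its arm and $n\le2$. Otherwise the vertices with $a>0$ have level 2, so $n\le4\le r$. By (\ref{antican}.1), we may assume from now on that
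$$
N>3.
$$
\end{say}

\begin{say}[Contracting some of the arms]\label{mmp}
Let $t$ be the largest number such that $-K_{W_0}-t\ell$ is pseudoeffective. The divisor $mB$ shows that $t\ge m(1-\frac1N)>2$.

For small $\lambda>0$ the divisor $-K-\lambda\ell$ is ample. Increase $\lambda$. Whenever ampleness fails for some $\lambda<t$, contract a curve $\Lambda$ with $(K+\lambda\ell)\cdot\Lambda=0$. It has $\ell\cdot\Lambda>0$ and $K\cdot\Lambda<0$. By \cite[3.3]{kmc}, such a contraction of a Du Val surface is the blow up of a smooth point with weights $(1,p')$ for some $p'\geq 1$. Thus $D\cdot\Lambda=1$ and $\Lambda^2=-1/p'$.

We end with a surface $W$ on which $-K_W-t\ell$ is nef and not big. It cannot define a fibration, since a general fiber would give $t\le2$. Hence $-K_W\equiv t\ell$.

Consider $D\cdot\ell$ plus the number of singular points of the surface on $\ell$. On $W_0$ this is 3. On $W$ it is at most 3 by adjunction, because $-(K_W+\ell)\cdot\ell>\frac12(D\cdot\ell)$. Each step raises $D\cdot\ell$ by the positive integer $p'(\ell\cdot\Lambda)$ and removes at most one singular point. So at each step $\ell\cdot\Lambda=1/p'$, and $\Lambda$ is attached to the far end of a Du Val arm of order $p'=\lambda<t$. This arm becomes a $D$-arm, with $\Lambda=(p',1)$. The coordinate $b$ is still the level.

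Thus $W$ is a star with $\theta=t/m$. If it has $j$ $D$-arms then $\ell^2=j/t$, and $K_W^2=jt$ is an integer. Adjunction gives $\frac jt+\sum\frac1p=1$, and $\rho(W)\le10-jt-\sum(p-1)$. Both sums run over the remaining Du Val arms. There are eight solutions.
$$
\begin{array}{c}
\begin{array}{lcccccccc}
\mbox{column}&1&2&3&4&5&6&7&8\\[1ex]
j&3&2&2&2&1&1&1&1\\
\mbox{Du Val arms}&-&3&5&2&3,3&2,6&2,4&2,3\\
t&3&3&5/2&4&3&3&4&6\\
\ell^2&1&2/3&4/5&1/2&1/3&1/3&1/4&1/6\\
\rho(W)\le&1&2&1&1&3&1&2&1
\end{array}\\ \ \\ \mbox{Table 1}
\end{array}
$$
From now on $\kappa$ refers to $W$. If $v$ is the number of vertices over points of $\ell$, then $\rho(S)\le\rho(W)+v$.

At the point $x$ of a $D$-arm, $(B\cdot D)_x$ exceeds the corresponding local intersection number on $X$ by $p'/m$. So $(B\cdot D)_x<(p'+1)/m$ by (\ref{setup}.1). Inversion of adjunction along $D$ gives
$$
mA(a,b)>a+(m-p'-1)b\quad\mbox{on a $D$-arm, for $b\geq 1$.}
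\eqno{(\ref{mmp}.1)}
$$
On a $D$-arm the lower bound in (\ref{branch}) is at least 1, by (\ref{type}.1) and $A(\Lambda)>\frac23$.

On a Du Val arm, a vertex with $a>p$ has
$$
c\ge\tfrac{N-1}p-\tfrac{N-b}{p+1}=\tfrac{N-1+(b-1)p}{p(p+1)}.
\eqno{(\ref{mmp}.2)}
$$
This exceeds $\frac1p$, and it exceeds $\frac2p$ if $b\ge3$. There is at most one toric vertex of level 2. Together with (\ref{count}) we get the following.
\medskip

{\it Claim \ref{mmp}.3.} If $\kappa\le\frac1p$, a Du Val arm with $p=2,3,4$ has at most $1,2,2$ toric vertices. If $\kappa\le\frac2p$, a Du Val arm with $p=3,5,6$ has at most $3,4,5$ toric vertices.
\end{say}

\begin{say}[The case $t\le m$]
This covers all $m\ge6$. By (\ref{stab}), $\kappa\le\ell^2$, and in column 3 even $\kappa\le\frac45(1-\frac N6)<\frac25$. So $\kappa\le1$, and $\kappa\le\frac2p$ for every Du Val arm. By (\ref{branch}) we may assume that all vertices are toric.

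By (\ref{mmp}.1), the vertices on a $D$-arm have $a\le p'$, so there are at most $p'<t$ of them. Adding $\rho(W)$, the $D$-arms and the bounds (\ref{mmp}.3), the eight columns give
$$
\rho(S)\le 7,\ 9,\ 9,\ 8,\ 9,\ 9,\ 8,\ 9 .
$$
\end{say}

\begin{say}[The case $t>m$]\label{large.t}
Now $(t,m)$ is $(4,3)$, $(6,3)$, $(6,4)$ or $(6,5)$, and $(S,\Delta)$ is K\"ahler--Einstein.
\medskip

{\it Claim.} Either $N\le\frac{2m}{t-m}$, and hence $\kappa\le3\ell^2$, or we are in column 7 and there is a vertex with $a=6$, $b=2$ over the point with $p=4$.
\medskip

We check the condition $A_\theta(w)\le1$ of (\ref{stab}). For a toric valuation on a $D$-arm, (\ref{mmp}.1) and $p'+1\le t$ give $A_\theta<A$. The same holds for $\ell$.

Let $w$ branch off one of these curves $C$ at $y$. Then
$$
\mu:=(R\cdot C)_y\le R\cdot\ell=\tfrac jm-(1-\tfrac1N)\tfrac jt\le\tfrac1m .
$$
So $A_\theta(C)<A(C)\le\frac1m$. As $mA_\theta(C)\in\z$, we get $A_\theta(C)\le0$. Let $a'\geq 1$ be the log discrepancy of $w$ with respect to $C$ on a toric resolution. Inversion of adjunction gives $1=A(w)>(1-\mu)a'$. Hence $a'=1$ and $A_\theta(w)=1+w(C)A_\theta(C)\le1$.

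Finally let $w$ be any vertex over a Du Val arm. Put $\delta=1/N$. Then (\ref{star}.3) gives
$$
1\ge\delta b+\sigma(\delta)a,\quad\mbox{where}\quad\sigma(\delta):=(1-\delta)\bigl(\tfrac1p+\tfrac jt\bigr)-\tfrac jm .
$$
In all our cases $\sigma(\frac13)\ge0$, so $\sigma(\delta)\ge(1-3\delta)\sigma(0)$. If $b\ge3$, it follows that $a\le1/\sigma(0)$. For the four pairs $(t,m)$ this gives $\frac ap\le\frac32,\,2,\,\frac43,\,\frac{10}9$. In each case $A_\theta(w)=\theta\frac ap-(\theta-1)b\le1$.

If $b=2$ then $A_\theta(w)=2-\theta w(\ell)$ and $w(\ell)\ge\frac2p$. So $A_\theta(w)>1$ in two cases only. One is the exception in the Claim. The other is $(t,m,p,a)=(6,5,3,4)$, which is impossible since $c=\frac{N+2}{12}>\frac{N+5}{30}=\kappa$. This proves the Claim.
\medskip

{\it Column 8.} Since $N>3$, we have $m=4$ or $5$. As $\kappa\le\frac12$, all vertices are toric. By (\ref{mmp}.3) the Du Val arms have at most $1+3$ of them. If $m=4$ then $N\le4$, so the $D$-arm has at most 4 vertices, one per level. If $m=5$, a vertex with $a>5$ on the $D$-arm has $b\ge2$ by (\ref{mmp}.1), so $c\ge\frac{N+10}{30}>\kappa$. Hence there is none, and (\ref{count}) again allows at most 4 vertices. Thus $\rho(S)\le1+8$.
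\medskip

In the remaining two columns $m=3$, and we use the following bounds. By (\ref{mmp}.1--2), a toric vertex with $a>p$ has $c\ge\frac{N+6}{12}$ on a $D$-arm and $c\ge\frac{N+1}6$ on the arm with $p=2$. If there is no such vertex, (\ref{count}) applies. A $D$-arm then has at most 3 toric vertices, where 2 need $\kappa_x>\frac16$ and 3 need $\kappa_x>\frac23$. The arm with $p=2$ has at most 2, and 2 need $\kappa_x>\frac12$.
\medskip

{\it Column 4.} Here $N\le6$ and $\kappa=\frac{N+3}6\le\frac32$. On each arm (\ref{star}.3) gives
$$
NA(a,b)\ge b+\tfrac{N-3}6\,a .
\eqno{(\ref{large.t}.1)}
$$
So the toric vertices with $a>0$ have level at most 5. Also, a vertex branching off $C\ne\ell$ is the only vertex, by (\ref{branch}).

Suppose that a vertex branches off $\ell$ at $x$. Then $\kappa_x\ge1$. We saw that all vertices over $x$ have $a=1$, so they are monomial with weights $(1,b)$. By convexity there is only one. At most $\frac12$ is left for the other points, so $v\le1+2+2+1$.

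Suppose that all vertices are toric. If none has $a>p$ then $v\le3+3+2$. Otherwise at most $\frac12$ is left for the other two arms. Then $v\le5+2+1$ if that vertex is on a $D$-arm, and $v\le4+2+2$ if it is not. Thus $\rho(S)\le1+8$.
\medskip

{\it Column 7.} Here $\kappa=\frac{N+3}{12}$, so toric vertices with $a>p$ occur only for $p=4$. On that arm (\ref{large.t}.1) holds. By (\ref{branch}) and (\ref{type}.2), a vertex branching off this arm is the only vertex. We may assume that there is none.

If $N\le6$ then $\kappa\le\frac34$ and all vertices are toric. The arm with $p=4$ has at most 4 vertices, of levels $2,\dots,5$. By (\ref{mmp}.2) and (\ref{count}), 4 vertices need $\kappa_x>\frac3{10}$. So at most one of the three arms attains its maximum of $3$, $2$ or $4$ vertices, and $v\le7$.

Otherwise $u=(6,2)$ is a toric vertex, and $\kappa-c(u)=\frac16$. Again all vertices are toric, and the other two arms have at most one each. The other vertices with $p=4$ precede $u$ and have $b\ge3$, hence $a\le6$ by the proof of the Claim. By (\ref{count}), applied to $u$, there are at most 3 of them. So $v\le6$.

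In both cases $\rho(S)\le2+7$. This completes the proof of (\ref{surf.thm}).\qed
\end{say}

\section{Existence}

\begin{say}[Anticanonical Seifert bundles]\label{bundle}
Let $(S,\Delta)$ be a log Del Pezzo orbifold that is locally toric. At a given point, let $u,u'$ be the generators of the two rays, multiplied by the orbifold multiplicities. The orbifold canonical bundle minus its zero section is locally the toric variety of the cone spanned by $(u,1)$ and $(u',1)$. So it is smooth iff $u-u'$ is primitive.

Assume that this holds everywhere and that $\pi_1^{orb}(S,\Delta)=1$. The unit circle bundle has finite fundamental group, and its universal cover $L$ is a pre-SE Seifert bundle over the same base. Its contact distribution has $c_1=0$, so $L$ is spin and is determined by (\ref{facts}.1).

To compute $\pi_1^{orb}$ we use curves $D=(h(x)z^2=f(x))\subset\cc^2$, where $fh$ has simple roots and $f$ is not constant. For these, $\pi_1(\cc^2\setminus D)=\z$, generated by a meridian $\gamma$. Indeed, the projection to the $x$-line has smooth, nonempty, connected fibers, so the group is generated by the two meridians in a general fiber. They become equal near a root of $f$. A loop around a curve at infinity is $\gamma^d$, where $d$ is the order of $hz^2-f$ along that curve.
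\end{say}

\begin{say}[The manifolds $kM_\infty\#nM_2$]\label{m2}
Let $k,n\ge1$. We get a large $b_2$ from a polygon with many sides, as in the toric examples of \cite{vc,cfo}. Large orbifold multiplicities make $H$ small, as in \cite{ko07}.

Put $e=n-1$ and let $D$ be the curve $x(x-1)z^2=f(x)$, where $f$ is general of degree $2n$. It has genus $n$. Compactify $\cc^2$ to $\f_e$ by adding the rays $E=(0,-1)$ and $F=(-1,-e)$. Then $D\equiv2E+(2e+2)F$ is smooth. It crosses $E$ at $x=0,1$ and crosses $F$ at two points that are not torus fixed. We have $K+\frac12D+E+F\equiv0$.

Define $u_i=-(\alpha_i,\beta_i)$ by
$$
\alpha_i=2i+3,\qquad\beta_i=e(2k+3)+k^2-i^2\qquad(1\le i\le k).
$$
Let $2b$ be the even one among $\beta_1+8$ and $\beta_1+9$, and put $u_0=(2,-2b)$. Then $u_1-u_0$ is $(-7,8)$ or $(-7,9)$, and $u_i-u_{i-1}=(-2,2i-1)$ for $i\ge2$. These vectors are primitive, and the absolute values of their slopes increase.

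Let $S$ be the toric surface with rays $(0,1)$, $(1,0)$, $G=(1,-b)$ and $u_1,\dots,u_k$. So $\rho(S)=k+1$. Let $C_i$ be the curve of $u_i$ and $m_i=\gcd(\alpha_i,\beta_i)$. Note that $C_k=F$ and $m_k=2k+3$. Set
$$
\Delta=\tfrac12D+\textstyle\sum_{i=1}^k(1-\frac1{m_i})C_i .
$$
The crepant transform of $\frac12D+E+F$ is $\frac12D+\frac12G+\sum C_i$. Therefore $H\equiv H_0:=\frac12G+\sum\frac1{m_i}C_i$, whose polygon is
$$
P=\{\xi\in\mathbb R_{\geq0}^2:\langle u_i,\xi\rangle\ge-1\mbox{ for }0\le i\le k\}.
$$
By the slope condition, each of the $k+3$ inequalities gives an edge. So $H$ is ample. The inequalities for $i=k$ and $i=0$ show that $\xi_1+e\xi_2\le\frac15$ and $\xi_2\le\frac15$ on $P$.
\medskip

{\it Smoothness.} The condition of (\ref{bundle}) holds at the points $C_{i-1}\cap C_i$. It holds at the two points of $D\cap F$ coming from $\f_e$, since $m_k$ is odd. It remains to check the two torus fixed points of $G$, both of which lie on $D$.

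The curve $G$ is the blow up of $(x=1/z=0)$ with weights $(1,b)$. There $D$ has the equation $x+f(0)z^{-2}+\cdots=0$, and using this as a coordinate in place of $x$ does not change the blow up. So at the first point the generators are $(2,0)$ and $(1,-b)$.

The second point is $G\cap C_1$, the image of $E$. The curve $E$ is the end of its minimal resolution next to $G$, and $D$ crosses $E$ at $x=1$. So the germ $(S,D+C_1)$ is toric, with the same cone as $(S,G+C_1)$, and the generators are $u_0$ and $u_1$. Both differences are primitive.
\medskip

{\it Fundamental group.} The equation of $D$ has order $1-2b$ along $G$, and $G$ is not in $\Delta$. So $\gamma^{1-2b}=\gamma^2=1$ and $\pi_1^{orb}(S,\Delta)=1$. Hence $L=kM_\infty\#nM_2$.
\medskip

{\it The metric.} An effective $M\equiv H$ has the form $H_0+\frac1\nu\operatorname{div}\phi$, where $\phi$ is a polynomial with exponents in $\nu P$. So $(S,\Delta+M)$ is crepant to
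$$
\bigl(\f_e,\ \tfrac12D+(1-c_1)E+(1-c_2)F+R\bigr),
$$
where $R\equiv c_1E+c_2F$ is $\frac1\nu$ times the closure of $(\phi=0)$, and $0\le c_1,c_2\le\frac15$.

On $\cc^2$ the multiplicity of $\frac12D+R$ is at most $\frac12+\frac25<1$. Since $R\cdot E\le c_2$, the divisor $\frac12D+(1-c_2)F+R$ has local intersection number at most 1 with $E$ at every point. Since $R\cdot F=c_1$, the same holds for $\frac12D+R$ and $F$. By inversion of adjunction the pair is lc. So $L$ is Sasakian--Einstein by (\ref{facts}.3).
\end{say}

\begin{say}[The manifold $2M_\infty\#2M_3$]\label{g2}
On $\f_3$ take a smooth $D\in|2E+6F|$ and a fiber $F$ transversal to it. Blow up the two points of $F\cap D$ to get $G,G'$, and contract the $(-2)$-curve $F$. (Contracting $E$ as well would give the surface of \cite[18, Case 6]{ko09}.) The resulting $S$ has $\rho(S)=3$. Put $\Delta=\frac23D+\frac12E$. On the resolution,
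$$
H\equiv\tfrac16E+\tfrac34F+\tfrac23(G+G'),\qquad H\cdot E=\tfrac14,\qquad H\cdot G=H\cdot G'=\tfrac1{12}.
$$
The complement of these curves is $\cc^2$, so $H$ is ample on $S$. At the singular point the generators are $(2,0)$ and $(-1,2)$, and their difference is primitive. The equation $z^2-f(x)$ of $D$ has order $-5$ along $G$, so $\pi_1^{orb}=1$. Hence $L=2M_\infty\#2M_3$.

For an effective $M\equiv H$, the pair $(S,\Delta+M)$ is crepant to
$$
\bigl(\f_3,\ \tfrac23D+(\tfrac23-r)E+\textstyle\sum c_iF_i+R_0\bigr).
$$
As in (\ref{ruled}), $r=R_0\cdot F$ and $\sum c_i+3r\le1$. The chosen fiber has coefficient at least $\frac14$.

Inversion of adjunction along the fibers shows that the pair is lc, except perhaps where a fiber $F_i$ is tangent to $D$. There $c_i+3r\le\frac34$. Both $\frac23D+\frac56F_i$ and, if $r>0$, $\frac23D+\frac1{3r}R_0$ are lc at that point. Since $\frac65c_i+3r<1$, our pair is lc by convexity. So $L$ is Sasakian--Einstein.
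\end{say}

\begin{say}[The manifolds $kM_\infty\#M_m$ for $1\le k\le8$ and $m\ge3$]\label{g1}
These examples are essentially in \cite{ko09,bg,bn}. Here is a uniform argument. Let $S$ be the blow up of $\p^2$ in $k$ general points, $D\in|-K_S|$ a smooth curve and $\Delta=(1-\frac1m)D$. An exceptional curve meets $D$ once, so $\pi_1^{orb}=1$.

We estimate the $\delta$-invariant. The $\alpha$-invariant of $S$ is at least $\frac13$ \cite{ch} and $H\equiv-\frac1mK_S$. So $\delta_x\ge\frac32\cdot\frac m3>1$ for $x\notin D$. For $x\in D$ use the flag $x\in D\subset S$. Its two expected vanishing orders are $\frac1{3m}$ and $\frac{9-k}{3m}$, and its log discrepancies are $\frac1m$ and 1. By \cite{az}, $\delta_x\ge\min\{3,\frac{3m}{9-k}\}\geq\frac98$. A Fano orbifold with $\delta>1$ is K\"ahler--Einstein, see \cite[Sec.~2]{jkpw}.
\end{say}

\begin{say}[Pre-SE examples with large $b_2$]\label{large}
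Take $W=\p(1,2,3)$ with a general $D$ of degree 6 and $m\in\{3,4,5\}$, or $W=\p(1,2,5)$ with a general $D$ of degree 10 and $m=3$. Let $\ell$ be the curve of degree 1. We use the coordinates of (\ref{star}) and the formulas of (\ref{stab}). In all these cases $\theta>1$.

Fix $k'\ge0$ and a large integer $N$ prime to 3. On each arm choose $u=(1,b)$ such that $0<c(u)\le2$ and $(p,\beta)-u$ is primitive. This is possible since $p-1$ has at most one prime factor. Extract these three divisors and blow up $k'$ general points of $\ell$. We get $S$ with $\rho(S)=4+k'$. Put $\Delta=(1-\frac1m)D+(1-\frac1N)\ell$. The smoothness condition of (\ref{bundle}) holds by construction.

The class $H$ is positive on the exceptional curves, and
$$
N(H\cdot\ell)=\bigl(1+N(\theta-1)\bigr)(\ell^2)_W-\textstyle\sum c(u)-k'>0
$$
for $N$ large. The exceptional curves have $A_\theta<1$. As in (\ref{stab}), $H$ is therefore represented by an effective divisor whose support is $S\setminus\cc^2$. So $H$ is ample.

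In the first case, with $k'\ge1$, the exceptional curves give the relations $\gamma^6=\gamma^{1-6b}=1$. In the second case $\gamma^3=\gamma^{10N}=1$. So $\pi_1^{orb}=1$. We get pre-SE structures on $kM_\infty\#M_m$ for $k\ge4$ and on $kM_\infty\#2M_3$ for $k\ge3$.
\end{say}

\begin{say}[Proof of (\ref{se.thm}) and (\ref{pos.thm})]
By (\ref{facts}.1), a nonzero torsion group determines $g$ and $m$, and $k=\rho(S)-1$. An Einstein structure is then quasi--regular by (\ref{facts}). So the necessity of the conditions follows from (\ref{kollar}), (\ref{surf.thm}) and the classification of rational homology spheres quoted in (\ref{earlier}).

For existence, the cases $k=0$, $kM_\infty$, $M_\infty\#2M_3$, $M_\infty\#3M_3$ and $M_\infty\#2M_4$ are quoted in (\ref{earlier}). The others are (\ref{m2}), (\ref{g2}), (\ref{g1}) and (\ref{large}).\qed
\end{say}

\begin{say}[Proof of (\ref{pi1.thm})]
Let $S^0$ be the smooth locus of $S$. By \cite[Prop.~9, Lem.~11]{ko09} there is an exact sequence
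$$
H_1(S^0,\z)\to\tors H^3(L,\z)\to(\z/m)^{2g}\to0,
$$
and $H_1(S^0,\z)$ is the sum of a cyclic group and a group of order at most 3.

In case (2) it follows that $g\ge1$ and $q\mid m$. If $g=1$ we apply (\ref{surf.thm}.3). If $g\ge2$ then $m=5$ by \cite[15]{ko09}, and (\ref{kollar}.2) applies.

In case (1) we get $3\mid m$ and $g\ge2$, so $m=3$ by \cite[15]{ko09}. If $g=2$ then $S^0$ has a connected \'etale cover of degree 9, which gives another cyclic log Del Pezzo surface. The preimage of $D$ is smooth, and it is connected since $D^2>0$. So it has genus at least 10, which is excluded by \cite[15]{ko09}. Hence $g\ge3$, and (\ref{surf.thm}.1) applies.\qed
\end{say}

\end{document}
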